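\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage[breaklinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\ev}{ev}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bD}{\mathbf{D}}

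\begin{document}
\title{Classification of smooth $D$-affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify smooth complex $D$-affine varieties without assuming that they are complete. We prove that such a variety has a finitely generated ring of regular functions, and that the map to the spectrum of this ring is smooth and projective, with fibers that are Fano manifolds with nef tangent bundle. Together with the recent proof of the Campana--Peternell conjecture by Jiang and Li, this shows that the smooth $D$-affine varieties are exactly the flag bundles over smooth affine varieties. We also prove that the algebra of global differential operators on a smooth $D$-affine variety is finitely generated.
\end{abstract}

\maketitle

\section{Introduction}

Beilinson and Bernstein \cite{BB} proved that on a complex flag variety $G/P$, just as on a smooth affine variety, a $\cD$-module is determined by its global sections. The property in question is the following. Throughout, varieties are irreducible and separated, and $\cD_X$-modules are quasi-coherent left modules.

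\begin{defin}
A smooth complex variety $X$ is \emph{$D$-affine} if $\Gamma(X,-)$ is exact on $\cD_X$-modules and $\Gamma(X,M)\neq 0$ for every $\cD_X$-module $M\neq 0$.
\end{defin}

On such a variety every $\cD_X$-module is generated by its global sections and has no higher cohomology (see \cite[Section 1.4]{HTT}, \cite[Section 1]{La}).

It is an old problem to determine which varieties are $D$-affine. For projective varieties the expected answer was the flag varieties. This was confirmed for toric varieties by Thomsen \cite{Th}, for homogeneous varieties by El Haloui and Rumynin \cite{ER}, and for surfaces by Rumynin \cite{Ru} and Langer \cite{La}. Two very recent preprints \cite{P1}, \cite{P2} show that a smooth projective $D$-affine variety is Fano with nef tangent bundle. The projective case thus reduces to the Campana--Peternell conjecture, which is the subject of the following theorem of Jiang and Li.

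\begin{theorem}[{\cite[Corollary 37.2]{JL}}]\label{CP}
Every complex Fano manifold with nef tangent bundle is a flag variety.
\end{theorem}

Much less is known when $X$ is not complete. A quasi-affine $D$-affine variety is affine \cite[Section 1]{La}. In general, as far as we know, it has not been shown that $\cO(X)$ is finitely generated, or even that a $D$-affine variety with only constant functions is complete. The main result of this paper describes all smooth $D$-affine varieties.

\begin{theorem}\label{structure}
Let $X$ be a smooth $D$-affine complex variety. Then $\cO(X)$ is finitely generated, $Y=\Spec\cO(X)$ is smooth, and the natural map $f:X\to Y$ is smooth and projective. The fibers of $f$ are Fano manifolds with nef tangent bundle.
\end{theorem}

Here a point counts as a Fano manifold and as a flag variety. In particular, a smooth $D$-affine variety without complete curves is affine, and one without nonconstant functions is projective. Combining Theorems \ref{CP} and \ref{structure} gives the classification.

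\begin{theorem}\label{classification}
A smooth complex variety is $D$-affine if and only if it admits a smooth projective morphism to a smooth affine variety all of whose fibers are flag varieties.
\end{theorem}

The preprint \cite{JL} is used only to identify the fibers in Theorem \ref{classification}; for fibers of dimension at most five one can use \cite{Ka} instead. No other result below depends on it. For projective $X$, Theorem \ref{structure} is due to \cite{P1}, \cite{P2}. Our proof does not use those papers, and what is new is the case of varieties that are not complete.

The main step is a finiteness theorem for global differential operators. It is stated precisely as Theorem \ref{model}, and it has the following consequence.

\begin{theorem}\label{fg}
Let $X$ be a smooth $D$-affine complex variety. Then $\Gamma(X,\cD_X)$ is a finitely generated $\CC$-algebra. Moreover, $X$ has a model over a finitely generated ring $S\subset\CC$ such that for every homomorphism from $S$ to an algebraically closed field $k$ of positive characteristic, the cotangent bundle $T^*X_k$ is proper over an affine scheme of finite type.
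\end{theorem}

Our method is reduction modulo $p$, where differential operators become an Azumaya algebra over the cotangent bundle \cite{BMR}. The use of this large center for problems in characteristic zero goes back to Tsuchimoto \cite{Ts} and to Belov-Kanel and Kontsevich \cite{BKK}. The difficulty is that $D$-affinity consists of infinitely many conditions and does not itself survive reduction. We extract from it a finite amount of data on a compactification of $X$, which does survive. This step is in the spirit of the homotopy finiteness theorems of To\"en and Vaqui\'e \cite{TV} and Efimov \cite{E}.

Finally, we determine which homogeneous spaces are $D$-affine. The complete ones were treated in \cite{ER}.

\begin{cor}\label{homogeneous}
Let $G$ be a connected complex linear algebraic group and $H$ a closed subgroup. Then $G/H$ is $D$-affine if and only if there is a closed subgroup $L\supset H$ such that $G/L$ is affine and $L/H$ is complete.
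\end{cor}

\section{Examples of $D$-affine varieties}

We begin with the easy half of Theorem \ref{classification}.

\begin{prop}\label{bundles}
Let $Y$ be a smooth affine variety and $X\to Y$ a smooth projective morphism whose fibers are flag varieties. Then $X$ is $D$-affine.
\end{prop}

\begin{proof}
A flag variety $F$ satisfies $H^1(F,T_F)=0$, and the family is \'etale locally trivial \cite{De}. So there is an affine \'etale cover $Y'\to Y$ with $X'=X\times_YY'\cong Y'\times F$. Let $M$ be a $\cD_X$-module and $M'$ its pullback to $X'$. By flat base change,
$$H^i(X,M)\otimes_{\cO(Y)}\cO(Y')=H^i(X',M')=H^i(F,\pi_*M'),$$
where $\pi:X'\to F$ is the projection, an affine morphism. The sheaf $\pi_*M'$ is a $\cD_F$-module, and it is nonzero if $M$ is. Since $F$ is $D$-affine \cite{BB} and $\cO(Y')$ is faithfully flat over $\cO(Y)$, we get $H^i(X,M)=0$ for $i>0$, and $H^0(X,M)\neq0$ if $M\neq 0$.
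\end{proof}

\begin{remark}
For the converse it would not be enough to know that the reductions of $X$ are proper over affine schemes. The universal vector extension of a complex elliptic curve is not complete and has only constant functions. In characteristic $p$ the extension class is killed by $p$, so every reduction contains an elliptic curve with quotient $\mathbb{G}_a$ and is proper over $\mathbb{A}^1$. We therefore also need functions to lift from characteristic $p$. This is part (iii) of Theorem \ref{model}.
\end{remark}

\section{Finiteness results}

In Sections 3--5, $X$ is a smooth $D$-affine variety of dimension $n$, and $A=\Gamma(X,\cD_X)$. By the theorems of Nagata and Hironaka there is an open embedding $j:X\to\bar X$ into a smooth complete variety whose complement is the support of an effective divisor $Z$, possibly empty. Thus $j$ is affine.

Fix a model of $(\bar X,Z)$ over a finitely generated ring $S_0\subset \CC$ such that $\bar X$ is smooth and proper with geometrically connected fibers and $Z$ is a relative Cartier divisor. Subscripts denote base change, and $S$ always denotes a finitely generated ring with $S_0\subset S\subset\CC$. Over any base, $\cD$ is the sheaf of relative crystalline differential operators, that is, the enveloping algebra of the relative tangent sheaf $T$.

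\begin{theorem}\label{model}
For all sufficiently large $S$, the following hold for every commutative $S$-algebra $k$.
\begin{enumerate}
\item[(i)] The $k$-algebra $A_k=\Gamma(X_k,\cD)$ is finitely generated, and $H^i(X_k,\cD)=0$ for $i>0$.
\item[(ii)] The scheme $\bar X_k$ is covered by affine open sets $\bar U$ such that, for $U=\bar U\cap X_k$, there are finitely many $q_i\in\cD(U)$ with
$$\cD(U)=\sum_i\cO(\bar U)\,q_i\,A_k.$$
\item[(iii)] $\cO(X_k)=\cO(X_S)\otimes_Sk$.
\end{enumerate}
\end{theorem}

We first set up a limit argument. Consider pairs $(S,B)$, where $B\subset\Gamma(X_S,\cD)\subset A$ is a finitely generated $S$-subalgebra. These pairs form a directed system with union $(\CC,A)$.

Let $\cA$ be one of the following sheaves of rings on $\bar X_S$:
$$\cO,\qquad \cD,\qquad \cR=\bigoplus_{m\geq0}\cD_{\leq m}t^m,\qquad \cS=\cR/t\cR=\Sym T.$$
Let $\bD(\cA,B)$ be the derived category of quasi-coherent sheaves of $(\cA,B)$-bimodules on which $S$ acts centrally. For $\cA=\cR$ and $\cA=\cS$ we take graded bimodules. We use the same notation for the pair $(\CC,A)$.

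\begin{defin}
An object of $\bD(\cA,B)$ is \emph{perfect} if it lies in the thick subcategory generated by the objects $\cA\otimes_{\cO}\cG\otimes^L_SB$, where $\cG$ is a perfect complex on $\bar X_S$, and by their grading shifts. It is \emph{$\cO$-perfect} if it is perfect as an object of $\bD(\cO,B)$.
\end{defin}

For $P\in\bD(\cA,B)$ and a larger pair $(S',B')$, put $P_{B'}=P\otimes^L_BB'$. By \emph{enlarging $B$} we mean passing to a larger pair and replacing every object $P$ by $P_{B'}$. This preserves perfect and $\cO$-perfect objects.

\begin{lemma}\label{limit}
Let $P,Q\in\bD(\cA,B)$ with $P$ perfect.
\begin{enumerate}
\item $\Hom(P,-)$ commutes with filtered colimits of bimodules, and
$$\Hom(P_A,Q_A)=\varinjlim\Hom(P_{B'},Q_{B'}).$$
The same holds on any open subset of $\bar X_S$. In particular, if $P_A=0$, then $P=0$ after enlarging $B$.
\item Every perfect object of $\bD(\cA,A)$ comes from a perfect object over some pair $(S,B)$.
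\end{enumerate}
\end{lemma}

\begin{proof}
For $P=\cA\otimes\cG\otimes^LB$, the complex $\RHom(P,Q)$ is $R\Gamma(\cG^\vee\otimes^L Q)$, or one of its graded pieces. This commutes with filtered colimits, so (1) holds for such $P$, and hence on the thick subcategory they generate.

For (2), a perfect object is a direct summand of a finite iterated cone of generators. Each perfect complex $\cG$ on $\bar X$ is defined over some $S$. By (1), the finitely many maps involved descend, as does the idempotent that defines the summand. Idempotents split in $\bD(\cA,B)$ because it has countable direct sums \cite[Proposition 3.2]{BN}.
\end{proof}

Put $E=j_*\cD_X$, a $(\cD_{\bar X},A)$-bimodule. The next lemma is the main use of $D$-affinity.

\begin{lemma}\label{Operfect}
The bimodule $E$ is $\cO$-perfect.
\end{lemma}

\begin{proof}
For any complex $M$ of $\cD_X$-modules, $D$-affinity gives $H^iR\Gamma(X,M)=\Gamma(X,H^iM)$. Hence $\cD_X$ is a compact generator of the derived category of $\cD_X$-modules. By the theorem of Ravenel and Neeman \cite[Theorem 2.1.2]{BV}, every compact object lies in the thick subcategory generated by $\cD_X$.

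Let $\cH$ be a perfect complex on $\bar X$. The object $\cD_X\otimes_{\cO}j^*\cH^\vee$ is compact, so
$$R\Gamma(\bar X,\cH\otimes^L E)=\RHom_{\cD_X}(\cD_X\otimes_{\cO}j^*\cH^\vee,\cD_X)$$
is a perfect complex of right $A$-modules.

Since $\bar X$ is smooth, the structure sheaf of the diagonal of $\bar X\times\bar X$ is a perfect complex. It therefore lies in the thick subcategory generated by the complexes $\cG\boxtimes\cH$ with $\cG,\cH$ perfect \cite[Theorem 3.1.1, Lemma 3.4.1]{BV}. Apply the corresponding integral transforms to $E$. We find that $E$ lies in the thick subcategory of $\bD(\cO,A)$ generated by the objects $\cG\otimes_{\CC}R\Gamma(\bar X,\cH\otimes^L E)$, and these are perfect.
\end{proof}

We need to descend $E$ as a $\cD$-module while keeping it $\cO$-perfect. The Rees algebra allows us to do both.

\begin{lemma}\label{descent}
For some pair $(S,B)$ there is an object $F\in\bD(\cD,B)$ that is perfect and $\cO$-perfect, with $F_A\cong E$.
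\end{lemma}

\begin{proof}
Consider the graded $(\cR,A)$-bimodule $\cE=\bigoplus_{m\geq0}Et^m$. The Spencer complex of the $\cD_{\bar X}$-module $E$ gives a complex
$$0\to\cR(-n)\otimes_{\cO}(\Lambda^nT\otimes E)\to\cdots\to\cR(-1)\otimes_{\cO}(T\otimes E)\to\cR\otimes_{\cO}E\to\cE\to0.$$
It is exact, because its reduction modulo $t$ is the Koszul resolution of $\cO$ over $\Sym T$, tensored with $E$. By Lemma \ref{Operfect}, $\cE$ is perfect. By Lemma \ref{limit}, $\cE\cong\cE'_A$ for a perfect object $\cE'\in\bD(\cR,B)$.

Let $P=\cS\otimes^L_{\cR}\cE'$ be the cone of $t$ on $\cE'$. It is perfect, and $P_A$ is the sheaf $E$ placed in graded degree $0$. Cover $\bar X_S$ by finitely many affine open sets on which $T$ has a basis $\xi_1,\dots,\xi_n$. On each of them the morphisms $\xi_i:P(-1)\to P$ become zero over $A$. After enlarging $B$ we may assume that they are zero.

On each open set of the cover, $P$ is then a direct summand of the Koszul complex
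$$K(\xi_1,\dots,\xi_n)\otimes_{\cS}P=\cO\otimes^L_{\cS}P.$$
Since $P$ is perfect, the right-hand side has only finitely many nonzero graded pieces. Hence so does $P$. In other words, $t:\cE'_{m-1}\to\cE'_m$ is a quasi-isomorphism for $m\gg0$.

Now put $F=\cE'/(t-1)\cE'=\varinjlim_m\cE'_m$. This is a perfect object of $\bD(\cD,B)$ with $F_A\cong E$, and it is isomorphic in $\bD(\cO,B)$ to $\cE'_m$ for $m\gg0$. Every graded piece of a perfect object of $\bD(\cR,B)$ is $\cO$-perfect, because $\cD_{\leq m}\otimes_{\cO}\cG$ has a finite filtration with quotients $\Sym^iT\otimes\cG$. So $F$ is $\cO$-perfect.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Let $F$ be as in Lemma \ref{descent}. We claim that after enlarging $B$ it has the following properties, each of which persists under further enlargement.
\begin{enumerate}
\item[(a)] $F\cong j_*j^*F$.
\item[(b)] $H^i(F)=0$ for $i>0$, and $H^0(F)$ is locally finitely generated as an $(\cO,B)$-bimodule.
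\item[(c)] There is $e\in H^0(\bar X_S,F)$, mapping to $1\in A$, such that $b\mapsto eb$ is a quasi-isomorphism $B\to R\Gamma(\bar X_S,F)$.
\item[(d)] There is a morphism $\varepsilon:F\to j_*\cD_{X_S}$ in $\bD(\cD,B)$ with $\varepsilon(e)=1$.
\end{enumerate}

For (a), the object $\cO_Z\otimes^LF$ is $\cO$-perfect and vanishes over $A$, so we may assume that it is zero. Local equations of $Z$ then act invertibly on $F$.

For (b), the top cohomology sheaf of an $\cO$-perfect object is locally finitely generated, and its formation commutes with enlarging $B$. If it sits in positive degree, it vanishes over $A$, and so it vanishes after enlarging $B$. Repeat this finitely many times.

For (c), the complex $R\Gamma(\bar X_S,F)$ is perfect over $B$, because $F$ is $\cO$-perfect and $\bar X_S$ is smooth and proper. Over $A$ it becomes $R\Gamma(X,\cD_X)=A$. So the class $1$ descends to a class $e$. The cone of the resulting map from $B$ is perfect and vanishes over $A$, hence over a larger $B$.

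For (d), we have $E=\varinjlim_{S'}j_*\cD_{X_{S'}}$. Since $F$ is perfect, the morphism $F\to F_A\cong E$ factors through some $j_*\cD_{X_{S'}}$. Replacing $(S,B)$ by $(S',S'B)$ gives $\varepsilon$. The section $\varepsilon(e)\in\Gamma(X_S,\cD)\subset A$ equals $1$ by (c).

The class $e$ defines a morphism $\cD_{X_S}\to j^*F$ in the derived category of left $\cD_{X_S}$-modules. By (d), its composite with $j^*\varepsilon$ is the identity. By (a) and (c), the map
$$B\cong R\Gamma(X_S,j^*F)\xrightarrow{\ \varepsilon\ }R\Gamma(X_S,\cD)$$
is therefore surjective on cohomology. It sends $b$ to $\varepsilon(eb)=b$. Consequently
\begin{equation}\label{sections}
\Gamma(X_S,\cD)=B,\qquad H^i(X_S,\cD)=0\quad\text{for } i>0.
\end{equation}
Likewise $H^0(F)\to j_*\cD_{X_S}$ is a surjection of bimodules. So (b) gives (ii) for $k=S$, and hence for every $k$.

The \v Cech complex of $\cD$ for a finite affine cover of $X_S$ is a bounded complex of flat $S$-modules. By \eqref{sections} it is exact in positive degrees. It therefore stays exact in positive degrees after any base change, and its $H^0$ commutes with base change. This proves (i). In particular, (i) and (ii) remain true for all larger $S$.

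It remains to prove (iii). Every coherent $\cD_X$-module is generated by finitely many global sections. So there is an exact sequence
$$\cD_X^{b_N}\to\cdots\to\cD_X^{b_0}\to\cO_X\to0,$$
where $N$ is the number of sets in an affine cover of $X_{S_0}$. Enlarge $S$ so that this complex is defined over $S$. Its homology sheaves are coherent $\cD_{X_S}$-modules and are $S$-torsion, so they vanish after we invert one element of $S$. Let $K$ be the kernel of the first map. By (i),
$$H^i(X_S,\cO)\cong H^{i+N+1}(X_S,K)=0\quad\text{for } i>0.$$
The same \v Cech argument now gives (iii), for this $S$ and all larger ones.
\end{proof}

\section{The center in positive characteristic}

Let $S$ be as in Theorem \ref{model}, and let $S\to k$ be a homomorphism to an algebraically closed field of characteristic $p>0$. We recall two facts.

First, the center of $\cD_{X_k}$ is the sheaf of functions on $T^*X_k^{(1)}$, where $(1)$ denotes the Frobenius twist, and $\cD_{X_k}$ is an Azumaya algebra of rank $p^{2n}$ over its center \cite[Theorem 2.2.3]{BMR}.

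Second, we use Shirshov's height theorem \cite{Sh}. If a finitely generated $k$-algebra satisfies a polynomial identity, then there are elements $w_1,\dots,w_s$ and an integer $h$ such that the algebra is spanned by the products $w_{i_1}^{a_1}\cdots w_{i_h}^{a_h}$ with $a_1,\dots,a_h\geq0$.

\begin{prop}\label{finite}
There are an affine $k$-scheme $W$ of finite type and a morphism $T^*X_k\to W$ such that the induced morphism
$$T^*X_k\to\bar X_k\times W$$
is finite.
\end{prop}

\begin{proof}
The algebra $A_k$ is finitely generated. It satisfies a polynomial identity, since it embeds in the generic fiber of an Azumaya algebra. Choose $w_1,\dots,w_s\in A_k$ as in Shirshov's theorem.

Each $w_i$ satisfies its reduced characteristic polynomial, whose coefficients are global functions on $T^*X_k^{(1)}$. Let $C_0$ be the $k$-algebra generated by all these coefficients. It is central in $A_k$, and $A_k$ is a finite $C_0$-module.

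Let $\bar U$ and $U$ be as in Theorem \ref{model}(ii). The ring $\cO(\bar U)$ is finite over $\cO(\bar U^{(1)})$, which is central in $\cD(U)$. So (ii) shows that $\cD(U)$ is a finite module over the Noetherian ring $\cO(\bar U^{(1)})\otimes_kC_0$. The same is then true of its center $\cO(T^*U^{(1)})$. Thus $T^*X_k^{(1)}\to\bar X_k^{(1)}\times\Spec C_0$ is finite. Since $k$ is perfect, we may undo the Frobenius twist.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fg}]
The first assertion is Theorem \ref{model}(i) for $k=\CC$. The second follows from Proposition \ref{finite}, since $\bar X_k$ is complete.
\end{proof}

We now return to characteristic zero.

\begin{prop}\label{curves}
\leavevmode
\begin{enumerate}
\item For every morphism $\varphi:C\to X$ from a smooth projective curve, the bundle $\varphi^*T_X$ is nef.
\item A closed irreducible curve in $X$ on which every element of $\cO(X)$ is constant is complete.
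\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose not. After replacing $C$ by a finite cover, $\varphi^*\Omega_X$ has a line subbundle $N$ of positive degree. Enlarge $S$ so that these data are defined over it, with $C_S$ smooth and projective with geometrically connected fibers. Choose $S\to k$ as above.

The ring of functions on the total space of $N_k$ is $\bigoplus_{i\geq0}H^0(C_k,N_k^{-i})=k$. So the composite $N_k\to T^*X_k\to W$ is constant. A fiber of $N_k$ maps isomorphically onto a line in a fiber of $T^*X_k$, and this line is contracted to a point of $\bar X_k\times W$. This contradicts Proposition \ref{finite}.

(2) Let $\varphi:C\to X$ be the normalization of the curve, and suppose that $C$ is not complete. Enlarge $S$ so that $\varphi$ is defined and finite over $S$. We may also assume that $C_S$ is the complement of a nonempty union of sections in a smooth projective curve with geometrically connected fibers, and that $C_S$ has a section $c$.

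For $r\in\cO(X_S)$, the function $\varphi^*r-r(\varphi(c))$ vanishes on $C$, and hence on $C_S$. Choose $S\to k$ as above. By Theorem \ref{model}(iii), every element of $\cO(X_k)$ is constant on $C_k$.

Using the zero section, we obtain a finite morphism
$$C_k\to X_k\to T^*X_k\to\bar X_k\times W$$
whose second component is constant. So $C_k$ is finite over $\bar X_k$, and therefore complete. This is a contradiction.
\end{proof}

\section{The affinization map}

From now on we use only Proposition \ref{curves} and the vanishing $H^i(X,\cO_X)=0$ for $i>0$, which holds because $\cO_X$ is a $\cD_X$-module.

\begin{lemma}\label{proper}
The ring $\cO(X)$ is finitely generated, and $f:X\to Y=\Spec\cO(X)$ is proper.
\end{lemma}

\begin{proof}
Since $X\times X$ is Noetherian, some finitely generated subalgebra $R_0\subset\cO(X)$ separates the same pairs of points as $\cO(X)$ does. Let $g:X\to\Spec R_0$ be the corresponding morphism. By Proposition \ref{curves}(2), every closed curve in a fiber of $g$ is complete. Hence the fibers of $g$ over closed points are complete.

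Embed $X$ as a dense open subset of a variety $X'$ that is proper over $\Spec R_0$. Let $g':X'\to Y'$ be the Stein factorization, so that $Y'$ is affine and the fibers of $g'$ are connected. For a closed point $y\in Y'$, the set $X\cap g'^{-1}(y)$ is open in $g'^{-1}(y)$. It is also complete, being closed in a fiber of $g$. So it is either empty or all of $g'^{-1}(y)$.

It follows that $X=g'^{-1}(Y'')$ for an open subset $Y''\subset Y'$. Thus $X\to Y''$ is proper and $\cO(Y'')=\cO(X)$. It remains to show that $Y''$ is affine.

Let $r_1,\dots,r_s\in\cO(Y')$ generate the ideal of $Y'\setminus Y''$. They have no common zero on $X$, so their Koszul complex on $X$ is exact. As $\cO_X$ has no higher cohomology, the complex of global sections is exact too. Hence the $r_i$ generate the unit ideal of $\cO(Y'')$. Each open set $Y''_{r_i}=Y'_{r_i}$ is affine, so $Y''$ is affine.
\end{proof}

Note that $f_*\cO_X=\cO_Y$. In particular $Y$ is normal and the fibers of $f$ are connected.

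\begin{lemma}\label{nef}
Every effective divisor on $X$ has nonnegative degree on every complete curve. The morphism $f$ is projective.
\end{lemma}

\begin{proof}
Let $s$ be a nonzero section of a line bundle $L$, and let $\varphi:C\to X$ be the normalization of a complete curve. Let $a$ be the order of vanishing of $s$ at a general point of $\varphi(C)$. Then $s$ vanishes to order at least $a$ at every point of $\varphi(C)$, so its $a$-jet is a nonzero section of $\varphi^*(\Sym^a\Omega_X\otimes L)$. This gives a nonzero map $\Sym^a\varphi^*T_X\to\varphi^*L$. The source is nef by Proposition \ref{curves}(1), so $\deg\varphi^*L\geq0$.

Now cover $X$ by finitely many affine open sets $U_i$. The complements $D_i=X\setminus U_i$ are divisors; put $H=\sum_i D_i$. Let $V\subset X$ be a complete subvariety of dimension $d>0$, and choose $U_i$ meeting $V$. The divisor $D_i|_V$ is big, because its complement is affine. All the divisors $D_l$ are nef on $V$, so
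$$H^d\cdot V\geq D_i^d\cdot V>0.$$
By the Nakai--Moishezon criterion, $H$ is ample on every fiber of $f$. Since $f$ is proper, $H$ is $f$-ample.
\end{proof}

The next step uses a result of Demailly, Peternell and Schneider \cite[Proposition 3.10]{DPS}: a projective manifold with nef tangent bundle and $\chi(\cO)\neq0$ is Fano. It is used in the same way in \cite{P2}.

\begin{lemma}\label{fano}
Let $Y^\circ\subset Y$ be a nonempty smooth open subset over which $f$ is smooth. Then every fiber $F$ over $Y^\circ$ is Fano with nef tangent bundle.
\end{lemma}

\begin{proof}
The bundle $T_F$ is a subbundle of $T_X|_F$ with trivial quotient. Suppose that its pullback to a curve has a quotient line bundle of degree $e$. Taking the pushout gives a quotient bundle of the pullback of $T_X$ of the same degree $e$, so $e\geq0$. Hence $T_F$ is nef.

Since $Y$ is affine, $R^if_*\cO_X=0$ for $i>0$. So $\chi(\cO_F)=1$, and $F$ is Fano.
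\end{proof}

Contractions of projective manifolds with nef tangent bundle are smooth (see \cite[Theorem 5.2]{DPS} and \cite[Theorem 4.4]{SW}). We need a version of this over an affine base, and we give a proof using stable maps. For the deformation theory of rational curves and for rationally connected varieties we refer to \cite{FP} and \cite{Ko}.

\begin{lemma}\label{smooth}
The variety $Y$ and the morphism $f$ are smooth.
\end{lemma}

\begin{proof}
Let $d$ be the dimension of a general fiber of $f$. We first construct a smooth variety $Y_1$ and a factorization
$$X\xrightarrow{\ g\ }Y_1\xrightarrow{\ h\ }Y$$
of $f$, with $g$ smooth, projective and surjective, and $h$ projective and birational. If $d=0$, take $Y_1=X$. Assume now that $d>0$.

By Lemma \ref{fano}, a general fiber $F$ is rationally connected. So it contains a rational curve on which $T_F$ is ample. Let $\cM$ be a connected component of the stack of $2$-pointed genus zero stable maps to $X$ that contains this curve. All these maps land in fibers of $f$, so $\cM$ is proper over $Y$.

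For any $(\varphi:C\to X,p_1,p_2)$ in $\cM$, the bundle $\varphi^*T_X$ is nef on each component of $C$. Hence $H^1(C,\varphi^*T_X(-p_1))=0$. So the map recording the pointed curve and the point $\varphi(p_1)$, from $\cM$ to the product of the stack of prestable curves with $X$, is smooth. Consequently:
\begin{itemize}
\item $\cM$ is smooth and irreducible;
\item $\ev_1:\cM\to X$ is smooth and proper, hence surjective;
\item maps with irreducible source are dense in every fiber $\cM_x=\ev_1^{-1}(x)$.
\end{itemize}

For $\varphi\in\cM$ with source $\mathbb{P}^1$, let $\rho(\varphi)$ be the number of summands of positive degree in $\varphi^*T_X$. Then $\rho(\varphi)=n-h^0(\varphi^*\Omega_X)$ is lower semicontinuous. It equals $d$ for general $\varphi$, so $\rho\leq d$ everywhere. The differential of $\ev_2|_{\cM_x}$ at $\varphi$ has the same image as the evaluation map
$$H^0(\mathbb{P}^1,\varphi^*T_X(-p_1))\to T_{\varphi(p_2)}X,$$
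so its rank is $\rho(\varphi)$.

The image of $(\ev_1,\ev_2)$ is therefore a closed irreducible subset of $X\times X$ of dimension $n+d$. Hence, for every $x$, all components of $\Gamma_x=\ev_2(\cM_x)$ have dimension at least $d$. By generic smoothness, $\cM_x$ contains a map with irreducible source and $\rho=d$. Such maps form an open substack $\cM^\circ$, and we have shown that $\ev_1:\cM^\circ\to X$ is surjective.

On $\cM^\circ$, the fibers at $p_1$ of the positive parts of the bundles $\varphi^*T_X$ form a rank $d$ subbundle of $\ev_1^*T_X$. Over general fibers of $f$ it is the pullback of $\ker df$. So the rational section of the Grassmann bundle of $T_X$ defined by $\ker df$ becomes regular after the smooth surjective base change $\cM^\circ\to X$. It is therefore regular. This gives a regular foliation $V\subset T_X$ of rank $d$ whose general leaves are the general fibers of $f$.

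The general curve in $\cM$ is tangent to $V$, hence all of them are. So $\Gamma_x$ lies in the leaf through $x$. In a foliation chart this leaf is a countable union of plaques, so each local component of $\Gamma_x$, having dimension at least $d$, is a plaque. Thus $\Gamma_x$ is smooth, and it is open and closed in the leaf. It is therefore the whole leaf.

It follows that every leaf is a projective manifold in which any two points are joined by a chain of rational curves. Such a manifold is rationally connected, and hence simply connected. So every leaf has trivial holonomy and trivial normal bundle. By Reeb stability the space of leaves is a complex manifold $Y_1$, and $g:X\to Y_1$ is a proper submersion. Also $f$ factors through a proper map $h:Y_1\to Y$.

The classifying map from $Y_1$ to the Hilbert scheme of $X$ over $Y$ is injective. It is a local isomorphism, because for a leaf $F$ the tangent space to $Y_1$ is all of $H^0(F,N_{F/X})$. It is proper, because $h$ is. Hence $Y_1$ is a connected component of the Hilbert scheme, and $X$ is its universal family. So $g$ and $h$ are algebraic and projective, and $h$ is birational. This completes the construction.

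Let $L$ be an $h$-ample line bundle on $Y_1$. Since $h$ is birational, the coherent sheaf $h_*L^{-1}$ is nonzero. Since $Y$ is affine, $L^{-1}$ then has a nonzero section, and so does $g^*L^{-1}$. If $h$ contracted a curve, then $g^*L^{-1}$ would have negative degree on a complete curve in $X$ mapping onto it. This contradicts Lemma \ref{nef}. So $h$ is finite and birational. As $Y$ is normal, $h$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
By Lemmas \ref{proper}, \ref{nef} and \ref{smooth}, the ring $\cO(X)$ is finitely generated, $Y$ is smooth, and $f$ is smooth and projective. Now apply Lemma \ref{fano} with $Y^\circ=Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
If $X$ is $D$-affine, then the fibers of $X\to\Spec\cO(X)$ are flag varieties by Theorems \ref{structure} and \ref{CP}. The converse is Proposition \ref{bundles}.
\end{proof}

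\section{The case of homogeneous spaces}

For a homogeneous space the fibers are visibly flag varieties, so Theorem \ref{CP} is not needed.

\begin{proof}[Proof of Corollary \ref{homogeneous}]
Suppose that $X=G/H$ is $D$-affine. By Theorem \ref{structure}, $Y=\Spec\cO(X)$ is an affine $G$-variety, and $X\to Y$ is equivariant, proper and surjective. Hence $Y=G/L$ for a closed subgroup $L\supset H$, and the fiber $L/H$ is complete.

Conversely, suppose that $G/L$ is affine and $L/H$ is complete. Let $L^\circ$ be the identity component of $L$, and put $L_1=L^\circ H$. Then $G/L_1$ is finite over $G/L$, so it is affine. The space $L_1/H$ is a complete homogeneous space of the connected linear group $L^\circ$, so it is a flag variety. Proposition \ref{bundles} applies to $G/H\to G/L_1$.
\end{proof}

\end{document}
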